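# Embeddability of complexes in the sphere is undecidable beyond the metastable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether a finite 2-complex embeds topologically in $S^4$. For $d\ge5$, no algorithm decides whether a finite $(d-2)$-complex embeds in $S^d$, either topologically or piecewise linearly. We reduce Hilbert's tenth problem over $\mathbb Q$ to every non-metastable case of codimension at least three. We also construct a finite 2-complex that embeds in $S^4$ topologically but not piecewise linearly.

## 1. Introduction

When does a finite complex embed in a sphere? In high dimensions, the classical complete obstructions apply in ranges where triple points play no role. Klein [Kl] gives such an obstruction for embeddings up to homotopy. The Haefliger–Weber theorem [We] gives one for embeddings of the complex itself. We study the second problem and ask whether any effective criterion exists beyond that range.

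For $k\le d$, let $\mathrm{TOP}(k,d)$ be the problem of deciding whether a finite simplicial complex of dimension at most $k$ admits a continuous injection into $\mathbb R^d$. Let $\mathrm{PL}(k,d)$ be the same problem for PL injections. Our complexes have dimension less than $d$, so we use $\mathbb R^d$ and $S^d$ interchangeably.

**Previous results.**

- Both problems are decidable in the metastable range $2d\ge3(k+1)$ [We, ČKV] and for $d\le3$ [MTW, MSTW]. The two problems coincide in these cases, and also whenever $d-k\ge3$ [Br].
- Matoušek, Tancer and Wagner [MTW] proved that $\mathrm{PL}(k,d)$ is NP-hard in all other cases, and undecidable when $k\ge d-1\ge4$. They raised the possibility that the NP-hard cases are undecidable.
- Filakovský, Wagner and Zhechev [FWZ] announced undecidability for $8\le d\le(3k+1)/2$. Skopenkov [Sk] found a gap and restated this as a conjecture. The argument needs a certain linking number to be $\pm1$, but it is only forced to be odd [KS].

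**New results.**

**Theorem A.** *$\mathrm{TOP}(d-2,d)$ is undecidable for every $d\ge4$. In particular, no algorithm decides whether a finite 2-complex embeds topologically in $\mathbb R^4$. For every $d\ge5$, $\mathrm{PL}(d-2,d)$ is also undecidable.*

**Theorem B.** *If $k\le d-3$ and $2d<3(k+1)$, then Hilbert's tenth problem over $\mathbb Q$ reduces to $\mathrm{PL}(k,d)=\mathrm{TOP}(k,d)$.*

**Theorem C.** *There is a finite 2-complex that embeds in $\mathbb R^4$ topologically but not piecewise linearly.*

To my knowledge no example as in Theorem C was known; compare [AN, Question 2].

Theorem A uses only the classical undecidability of Hilbert's tenth problem over $\mathbb Z$ [Ma]. The main theorem of the recent preprint [O] is that no algorithm decides whether an integer polynomial has a rational zero. That theorem is used only for the cases $k\le d-3$ of the following consequence.

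**Corollary.** *$\mathrm{TOP}(k,d)$ is decidable if and only if $d\le3$ or $2d\ge3(k+1)$. The same holds for $\mathrm{PL}(k,d)$ when $d\ne4$.*

This includes the conjecture above and the boundary case $2d=3k+2$. I do not settle $\mathrm{PL}(k,4)$ for $k=2,3,4$, because the four-dimensional construction uses wild embeddings. Nor do these theorems address embeddings up to homotopy.

**Method.** Encoding Diophantine equations by linking numbers follows [ČKM+, FWZ]. The use of an odd parameter in higher codimension was suggested in [Sk, KS].

There are two further tools. Section 3 forces a codimension-two intersection number to be exactly $\pm1$. It applies Stallings' theorem, in the spirit of [FKT], at every prime. Section 4 embeds annuli with arbitrarily complicated boundaries in a four-manifold. It adapts the mapping swirl of Ancel and Guilbault [AG], a relative of Giffen's shift spinning.

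## 2. Preliminaries

### Diophantine systems

A *system* has unknown vectors $\mathbf u_1,\mathbf v_1,\dots,\mathbf u_n,\mathbf v_n$, each with two coordinates, and finitely many equations
$$\Big(\sum_j\alpha_j\mathbf u_j+\beta_j\mathbf v_j\Big)_i=1,\qquad \alpha_j,\beta_j\in\mathbb Z. \tag{1}$$
The coordinate $i\in\{1,2\}$ is the *type* of the equation. A *weak solution* over a ring $R\subset\mathbb Q$ consists of vectors in $R^2$ that satisfy the equations and have $\mathbf v_j\in\mathbb Q\mathbf u_j$ for all $j$. It is *strong* if $\mathbf v_j\in\mathbb Z\mathbf u_j$ for all $j$.

**Lemma 1.** *Let $R$ be $\mathbb Z$ or the ring $\mathbb Z_{(2)}$ of rationals with odd denominator. From an integer polynomial $P$ one can compute a system for which the following are equivalent: $P$ has a zero over $R$; there is a weak solution over $R$; there is a strong solution over $R$. For $R=\mathbb Z$, the system includes $(\mathbf u_j)_1=1$ for every $j$.*

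*Proof.* Impose $(\mathbf u_j)_1=1$ for every $j$. Weak solutions then have the form $\mathbf u_j=(1,y_j)$, $\mathbf v_j=(x_j,x_jy_j)$. Impose $y_1=1$. Using $\mathbf u_1=(1,1)$, any affine integer equation among first coordinates, or among second coordinates, can be written as (1).

Rewrite $P=0$ using affine equations and equations $z=xy$. Represent each variable by some $y_j$. For $z=xy$, take new indices $h,j$ and impose
$$y_h=1,\quad (\mathbf v_h)_2=x,\quad (\mathbf v_j)_1=(\mathbf v_h)_1,\quad y_j=y,\quad (\mathbf v_j)_2=z .$$
Weak solutions now exist exactly when $P$ has a zero. Over $\mathbb Z$ they are strong.

Over $\mathbb Z_{(2)}$, replace each pair $(\mathbf u,\mathbf v)$ by two pairs $(\mathbf e,\mathbf u)$, $(\mathbf e',\mathbf v)$, and impose $\mathbf e=\mathbf e'$. Since $\mathbf u\neq0$, a weak solution still has $\mathbf v\in\mathbb Q\mathbf u$. It becomes strong when $\mathbf e$ is chosen to generate the cyclic group $\mathbb Z\mathbf u+\mathbb Z\mathbf v$. ∎

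Solvability over $\mathbb Q$ reduces to solvability over $\mathbb Z_{(2)}$. Homogenize with a denominator $z$, and express $z\ne0$ as $zz'=1+a^2+b^2+c^2+e^2$.

### Linking

For a closed oriented manifold $G$ mapped continuously to $\mathbb R^d$, write $\mathrm{lk}_G$ for the cohomology class on the complement given by linking number with $G$.

Suppose two discs $D,D'$ of complementary dimensions meet at one interior point. Their intersection number $D\cdot D'$ is the degree of the Gauss map on $\partial(D\times D')$. It is unchanged by shrinking the discs. If $D'\subset G$ and $D$ meets $G$ nowhere else, it equals $\pm\mathrm{lk}_G(\partial D)$. These notions require no tameness.

**Lemma 2.** *Let $F,G$ be closed oriented manifolds of dimension at most $d-2$, and let $S$ be a sphere, with $\dim F+\dim G+\dim S=2d-2$. Map them to $\mathbb R^d$ with pairwise disjoint images. Then $w=\mathrm{lk}_S$ satisfies*
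$$\langle w\smile \mathrm{lk}_G,[F]\rangle=\pm\langle w\smile \mathrm{lk}_F,[G]\rangle. \tag{2}$$
*The sign depends only on the dimensions, so (2) also holds for integer combinations of such classes $w$.*

*Proof.* The Gauss maps give classes $\omega_{FG},\omega_{FS},\omega_{GS}$ of degree $d-1$ on $F\times G\times S$. By the Arnold relation in the configuration space of three points [Co], their three pairwise products sum to zero with suitable signs.

Since $H^{d-1}(F)=H^{d-1}(G)=0$, both $\omega_{FS}$ and $\omega_{GS}$ have the form $\pm w\times[S]^*$. Their product vanishes. Evaluating the other two products on the fundamental class gives (2). ∎

## 3. Forcing intersection number one

We use the following known result. For $2\le p\le q$ there is a $q$-complex $E_{p,q}$ containing a maximal simplex $\sigma$ of dimension $p$ and a $q$-sphere $\Sigma^0$ disjoint from $\sigma$. Writing $E^-_{p,q}=E_{p,q}\setminus\operatorname{int}\sigma$, it has these properties.

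- **(E1)** There is a PL map $E_{p,q}\to\mathbb R^{p+q}$ whose only double point is a transverse crossing of $\operatorname{int}\sigma$ with an open $q$-simplex of $\Sigma^0$.
- **(E2)** In every embedding $E^-_{p,q}\to\mathbb R^{p+q}$, the linking number of $\partial\sigma$ and $\Sigma^0$ is odd.
- **(E3)** If $p=q\ge3$, every positive odd integer is the absolute value of this linking number for some PL embedding.

Properties (E1) and (E2) are due to van Kampen and Segal–Spież [SS]; see [KS, Lemmas 3.1 and 1.3]. There (E2) is proved for all PL maps that keep disjoint simplices disjoint, so it holds for topological embeddings by approximation. Property (E3) is [KS, Theorem 1.4] combined with Weber's theorem, as noted in [KS, §1].

**Proposition 3.** *Let $2\le p\le q$ and $d=p+q$. There is a $q$-dimensional polyhedron $Q_{p,q}\subset[-1,1]^d$ that contains*
$$D=[-1,1]^p\times0,\qquad D'=0\times[-1,1]^q$$
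*and agrees with $D\cup D'$ near the boundary of the cube, with the following property. In every topological embedding $Q_{p,q}\to\mathbb R^d$, the number $D\cdot D'$ is odd. If $p=2$, it is $\pm1$.*

*Proof.* Add to $D\cup D'$ a small copy of the image in (E1), placed so that its two crossing sheets agree with $D$ and $D'$ near the origin. By (E2), $t=D\cdot D'$ is odd in every embedding.

Suppose $p=2$. In $S^d=S^2*S^{d-3}$, take the sphere $P=S^2$ and
$$\Theta=\{z_1,z_2,z_3\}*S^{d-3},\qquad z_i\in P.$$
Thus $\Theta$ consists of three $(d-2)$-discs $\Theta_i$ with common boundary, and $P$ crosses $\Theta_i$ once, at $z_i$. Add a small PL copy of $P\cup\Theta$ with $z_1=0$, so that $P$ and $\Theta_1$ agree with $D$ and $D'$ near $0$. This completes $Q_{2,q}$.

Fix any topological embedding. Put $\pi=\pi_1(S^d\setminus\Theta)$, with lower central series $\gamma_1=\pi,\gamma_2,\dots$. Alexander duality gives $H_2(S^d\setminus\Theta)=0$ and
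$$H_1(\pi)=\langle e_1,e_2,e_3\mid e_1+e_2+e_3=0\rangle,$$
where $e_i$ is dual to $\Theta_i$. In particular $H_2(\pi)=0$.

Stallings' theorem [St] says that a homomorphism which is bijective on $H_1$ and onto on $H_2$ induces isomorphisms of all lower central quotients. Hence $\pi$ has the lower central quotients of the free group on lifts of $e_1,e_2$.

*Claim. For every $N$ there is $m_i\in\pi$ of class $e_i$ such that every loop in the complement sufficiently close to $z_i$ is conjugate, modulo $\gamma_{N+1}$, to a power of $m_i$.*

Choose open balls $U_0\supset\dots\supset U_N$ about $z_i$. Require that $U_0\cap\Theta\subset\operatorname{int}\Theta_i$, and that $U_{j+1}\cap\Theta$ lie in the component of $U_j\cap\Theta$ containing $z_i$. By duality, $U_j\setminus\Theta$ is connected, and
$$H_1(U_j\setminus\Theta)\cong H_c^{d-2}(U_j\cap\Theta)$$
is free abelian on the components of $U_j\cap\Theta$, naturally in $j$.

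Let $m_i$ be a loop in $U_N\setminus\Theta$ representing the component of $z_i$. It generates the image of $H_1(U_{j+1}\setminus\Theta)$ in $H_1(U_j\setminus\Theta)$. So the images $I_j\subset\pi$ of the groups $\pi_1(U_j\setminus\Theta)$ satisfy
$$I_{j+1}\subset\langle m_i\rangle[I_j,I_j].$$
If $I_j\subset\langle m_i\rangle\gamma_{j+1}$, then $[I_j,I_j]\subset\gamma_{j+2}$. Induction gives $I_N\subset\langle m_i\rangle\gamma_{N+1}$, proving the claim.

Take $N=|t|$ and remove three small discs about the $z_i$ from $P$. After conjugating the $m_i$, the remaining surface gives
$$m_1^{t_1}m_2^{t_2}m_3^{t_3}=1\quad\text{in }\pi/\gamma_{N+1}.$$
Abelianizing shows that the three exponents are equal. Linking with $\Theta_1\cup\Theta_2$ shows that their common value is $\pm t$.

Suppose a prime $\lambda$ divides this value. Write the value as $nr$, where $n>1$ is a power of $\lambda$ and $\lambda\nmid r$. Apply the Magnus expansion in the free associative algebra $\mathbb F_\lambda\langle X,Y\rangle$, modulo terms of degree greater than $n$. It factors through $\pi/\gamma_{N+1}$ because $n\le N$.

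The $m_i$ have linear terms $X$, $Y$ and $-X-Y$. Since $(1+\xi)^n=1+\xi^n$, the relation becomes
$$r\big(X^n+Y^n+(-X-Y)^n\big)=0 .$$
But the coefficient of the word $X^{n-1}Y$ is $\pm r\ne0$. Hence no prime divides $t$. ∎

## 4. Embedding books

Let $\ell_1,\dots,\ell_r$ be closed edge paths in a finite graph $\Gamma$, which may be disconnected. The *book on $\Gamma$ along these loops* is obtained by adding a circle $C=S^1$, the *binding*, and $r$ annuli $S^1\times[0,1]$, the *pages*. The $i$-th page is attached by $\ell_i$ at one end and by the identity of $C$ at the other. A book is a finite 2-complex.

**Proposition 4.** *Let $\Gamma$ be a PL graph in $S^1\times\partial D^3$. Suppose each $\ell_i$ has degree one around $S^1$. Then the inclusion of $\Gamma$ extends to a topological embedding of the book in $S^1\times D^3$ that meets the boundary only in $\Gamma$.*

*Proof.* Remove a circle $S^1\times\mathrm{pt}$ in the boundary that misses $\Gamma$. We may then work in $(\mathbb R/\mathbb Z)\times\mathbb R^2\times[0,\infty)$, with $\Gamma$ at height zero.

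Subdivide the domain circles finely. At height $h$, displace the image of each domain vertex $z$ by $h\delta_z$, for generic vectors $\delta_z\in\mathbb R^3$. Two nonadjacent segments are coplanar for only finitely many $h$. Two adjacent segments are collinear for only finitely many $h$. So for some $\varepsilon>0$ the displaced loops form an embedded link at each height $0<h\le\varepsilon$. This embeds a collar of each page.

At height $\varepsilon$, write the $i$-th component as $x\mapsto(x+g_i(x),p_i(x))$. The function $g_i$ can be taken real-valued on $\mathbb R/\mathbb Z$ because the degree is one. Continue the page by
$$\varphi_i(x,s)=\big(x+g_i(x)+s,\ e^{-s}p_i(x),\ \varepsilon+1-e^{-s}\big),\qquad s\ge0 .$$
Each level is a rotated and rescaled copy of the link. These half-open annuli are therefore disjointly embedded.

Choose $M>\max|g_i|$, and put
$$\rho=s+\min(1,s/M)\,g_i(x),\qquad \theta=x+\rho .$$
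For fixed $x$, the function $\rho$ increases strictly from $0$ to $\infty$. Thus $(x,s)\mapsto(\theta,\rho)$ is a homeomorphism of $S^1\times[0,\infty)$ that fixes the boundary.

For $s\ge M$, the first coordinate of $\varphi_i$ is exactly $\theta$. In the new coordinates, $\varphi_i$ therefore converges uniformly to $(\theta,0,\varepsilon+1)$ as $\rho\to\infty$. Use this circle as the binding. The resulting map of the compact book is continuous and injective. ∎

## 5. Proof of Theorem A for $d=4$

Fix a system over $\mathbb Z$ from Lemma 1. We construct a 2-complex $K$ such that a strong solution gives an embedding of $K$, and an embedding gives a weak solution.

### The complex

Let $\Gamma$ be a star with $n$ edges and a figure eight $u_j\vee v_j$ at its $j$-th leaf. For each equation (1), choose a loop in $\Gamma$ of class $\sum\alpha_ju_j+\beta_jv_j$. Start with $\Gamma\times[-1,1]$, and write $\Gamma_1=\Gamma\times\{1\}$ and $\Gamma_2=\Gamma\times\{-1\}$.

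*Linear part.* Take two copies $Q^\pm$ of $Q_{2,2}$, and call their distinguished discs $D_1^\pm,D_2^\pm$. For $i=1,2$, attach a book to the graph $\Gamma_i\sqcup\partial D_i^+\sqcup\partial D_i^-$. Its loops are the two circles $\partial D_i^\pm$ and the loops of the equations of type $i$. Call its binding $C_i$.

The discs $D_i^\pm$ and their two pages form a sphere $\Sigma_i$. The spheres $\Sigma_1,\Sigma_2$ meet only at the centres of $Q^\pm$.

*Nonlinear part.* For each $j$, add the following pieces. We omit the index $j$ and identify $v$ with $v\times\{0\}$.

1. A copy of $Q_{2,2}$, with boundary circles $b=\partial D$ and $b'=\partial D'$.
2. An annulus $A$ whose middle circle is identified with $u\times\{\frac12\}$. Call its boundary circles $u'$ and $u''$, oriented like $u$.
3. A tripod joining $u',b,v$, and an arc joining $u''$ to $b'$.
4. A book on the graph consisting of these five circles, the tripod and the arc, along the four loops
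$$u',\qquad u'[b,v],\qquad u'',\qquad u''b' .$$
Call its binding $C$.

The result is $K$. A triangulation of $K$ can be computed from the system.

### A strong solution gives an embedding

Write $S^4=B^4_-\cup(S^3\times[0,1])\cup B^4_+$. Put $Q^\pm$ in $B_\pm^4$, bounded by the two copies of the same Hopf link in $S^3$. Let $W_1,W_2$ be disjoint regular neighbourhoods of its components. With $Y=T^2\times[0,1]$, we have
$$S^3\times[0,1]=(W_1\times[0,1])\ \cup\ (Y\times[-1,1])\ \cup\ (W_2\times[0,1]).$$
Identify $H_1(Y)$ with $\mathbb Z^2$ by taking degrees in $W_1$ and $W_2$.

Let the solution have $\mathbf v_j=x_j\mathbf u_j$. Choose disjoint solid tori $V_j=S^1\times D^2$ in $\operatorname{int}Y$, with cores of class $\mathbf u_j$. Embed $u_j$ as a longitude $S^1\times\mathrm{pt}$ of $\partial V_j$. Embed $v_j$ in $\partial V_j$ with class $x_j$ longitudes plus one meridian, meeting $u_j$ once. Embed the star outside the solid tori. This embeds $\Gamma\times[-1,1]$ in $Y\times[-1,1]$.

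Equation (1) says that each loop of type $i$ has degree one in $W_i\times[0,1]\cong S^1\times D^3$. So do the circles $\partial D_i^\pm$. Proposition 4 embeds the $i$-th linear book there.

For the nonlinear part, work in $V\times[-1,1]$, where $V=V_j$. Place $u',u''$ as interior longitudes of $V\times\{0\}$. Embed $A$ as the product of $S^1$ with a two-segment path in $D^2\times[0,\frac12]$. It meets $\partial V\times[-1,1]$ only in $u\times\{\frac12\}$.

Put $Q_{2,2}$ in a small 4-ball resting on $V\times\{0\}$ from above, away from $A$, with $b\cup b'$ in $V\times\{0\}$. Draw the tripod and the arc in $V\times\{0\}$, with their interiors away from $\partial V$.

The four loops in item 4 have degree one in $V$. Proposition 4 embeds their book in $V\times[-\frac12,0]$, whose interior has not yet been used. This embeds $K$.

### An embedding gives a weak solution

Suppose $K\subset\mathbb R^4$ is any topological embedding. Put $w_1=\mathrm{lk}_{\Sigma_2}$ and $w_2=\mathrm{lk}_{\Sigma_1}$. By Proposition 3, we can orient the spheres so that $w_i(C_i)=w_i(\partial D_i^+)=1$. Define
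$$\mathbf u_j=(w_1(u_j),w_2(u_j)),\qquad \mathbf v_j=(w_1(v_j),w_2(v_j)).$$
The pages of the $i$-th linear book miss $\Sigma_{3-i}$, so these vectors satisfy (1).

Fix $j$, and let $w$ be an integer combination of $w_1,w_2$ with $w(u)=0$. We must show that $w(v)=0$. The class $w$ vanishes on $u'$, $u''$ and $C$. It also vanishes on $b$, which bounds $D$.

The pages along $u'$ and $u'[b,v]$ form an annulus. Close it up with a twice-punctured torus mapped into the graph. This gives a map of a closed oriented surface $F$ of genus two, with a symplectic basis $b,v,u',c'$.

Similarly, the other two pages, the arc and $D'$ give a map of a torus $G$, with a basis $u'',c''$. The images of $F$ and $G$ miss both spheres and meet each other exactly in $C$. We have
$$\mathrm{lk}_G(b)=\pm1,\qquad \mathrm{lk}_G(u')=0,\qquad \mathrm{lk}_F(u'')=0. \tag{3}$$
The first equality is Proposition 3. For the second, use the equation $(\mathbf u_j)_1=1$. Its page shows that $u'$ bounds a chain in the union of one half of $A$, $\Gamma\times[\frac12,1]$, the first linear book and $D_1^+$. This chain misses $G$. Using the other half of $A$ gives a chain bounded by $u''$ that misses $F$.

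Choose an open neighbourhood $U$ of $C$ that misses the spheres and these two chains, and on which $w$ vanishes. This is possible by continuity of Čech cohomology, since $w|_C=0$. Choose annuli about $C$ in $F$ and in $G$ that map into $U$.

Approximate both maps closely by generic smooth immersions. All intersections between $F$ and $G$ then lie in these annuli. Their algebraic sum is zero, since the surfaces are closed. Remove them in pairs by tubing $F$ along arcs in the annulus of $G$. We obtain an oriented immersed surface $F'$ disjoint from $G$. Its new handles lie in $U$, and (3) still holds with $F'$ in place of $F$.

Apply (2) to $F'$ and $G$. The right side is zero because both $w$ and $\mathrm{lk}_{F'}$ vanish on $u''$. On the left side:

- the new handles contribute zero, because $w|_U=0$;
- the pair $(u',c')$ contributes zero, because $w$ and $\mathrm{lk}_G$ vanish on $u'$;
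- the pair $(b,v)$ contributes $\pm w(v)$.

Hence $w(v)=0$, and so $\mathbf v_j\in\mathbb Q\mathbf u_j$. Lemma 1 and [Ma] now show that $\mathrm{TOP}(2,4)$ is undecidable. ∎

## 6. Proof of Theorem A for $d\ge5$

Again fix a system over $\mathbb Z$. In $S^d=S^1*S^1*S^{d-4}$, let $\Sigma_1,\Sigma_2$ be the joins of the two circles with $S^{d-4}$. The complement of their union is homotopy equivalent to $T^2$. Form $K$ from $\Sigma_1\cup\Sigma_2$ as follows.

1. For $i=1,2$, glue a copy of $Q_{2,d-2}$ along $D'$ to a disc in $\Sigma_i\setminus\Sigma_{3-i}$. Write $a_i=\partial D$.
2. For each $j$, add $G_j=S^1\times S^{d-3}$. Glue a copy of $Q_{2,d-2}$ to it along $D'$, and write $b_j=\partial D$. Attach an annulus from $S^1\times\mathrm{pt}\subset G_j$ to a new circle $u_j$. Add a circle $v_j$.
3. For each equation of type $i$, add a disc whose centre is identified with a new point of $\Sigma_{3-i}\setminus\Sigma_i$. Call its boundary $e$.
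4. Join a new vertex $o_j$ by arcs to $u_j,v_j,b_j$. Join a base point by arcs to all the $o_j$, $a_i$ and $e$.
5. Attach a 2-cell along each $[b_j,v_j]$, based at $o_j$. For each equation, attach a 2-cell along $\big(\prod_j u_j^{\alpha_j}v_j^{\beta_j}\big)a_i^{-1}e^{-1}$.

*A topological embedding gives a weak solution.* Put $w_i=\mathrm{lk}_{\Sigma_i}$, oriented so that $w_i(a_i)=1$ by Proposition 3. For an equation of type $i$ we have $w_i(e)=0$. Hence the linking vectors of the $u_j,v_j$ satisfy (1).

The cell along $[b_j,v_j]$ gives a map of a torus $F$ that misses $G_j$ and both spheres. If a combination $w$ vanishes on $u_j$, then $w|_{G_j}=0$. Also $w(b_j)=0$ and $\mathrm{lk}_{G_j}(b_j)=\pm1$. So (2) gives $w(v_j)=0$.

*A strong solution gives a PL embedding.* Keep $\Sigma_1\cup\Sigma_2$ standard, and put every copy of $Q_{2,d-2}$ in a small ball. The circles $a_1,a_2$ identify the fundamental group of the complement of the spheres with $\mathbb Z^2$.

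In that complement, choose disjoint tubular neighbourhoods $N_j=S^1\times D^{d-1}$ of circles of class $\mathbf u_j$. Embed $G_j$ standardly in $N_j$. Put $o_j,u_j,v_j$ and the arcs between them in $\partial N_j$, with $u_j$ a longitude and $v_j$ of class $\mathbf v_j\in\mathbb Z\mathbf u_j$. The annulus to $u_j$ and the arc to $b_j$ run inside $N_j$. The other arcs run outside.

Embed each disc of item 3 as a cone in a small ball. Choose the linking number of $e$ with $\Sigma_{3-i}$ so that the corresponding word has class zero in $\mathbb Z^2$. Its $i$-th coordinate is already zero by (1).

Let $Z$ be the union of the spheres, the $G_j$, and smaller concentric closed balls containing the sets $Q_{2,d-2}\setminus(D\cup D')$. The group $\pi_1(N_j\setminus Z)$ is $\mathbb Z^2$, so $[b_j,v_j]$ is null-homotopic there. The complement of $Z\cup\bigcup\operatorname{int}N_j$ has fundamental group $\mathbb Z^2$ with basis $a_1,a_2$, so the other words are null-homotopic there.

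Thus all the cells of item 5 map into $S^d\setminus Z$. The part of $K$ already placed in this open manifold has dimension at most two. Since $d\ge5$, general position makes the extension an embedding. ∎

## 7. Proof of Theorem B

Write $d=3l+1+\epsilon$ with $\epsilon\in\{0,1,2\}$. The hypotheses give $l\ge2$ and $k\ge2l+\epsilon$. A complex PL embeds in $S^d$ if and only if its cone PL embeds in $S^{d+1}$, as one sees from the link of the apex. So it suffices to treat
$$k=2l,\qquad d=3l+1 .$$
All embeddings in this section are PL.

### An odd parameter

Put $L=E^-_{l+1,l+1}*S^{l-2}$. It has dimension $2l$. It contains the $l$-sphere $a=\partial\sigma$ and the $2l$-sphere $\Sigma=\Sigma^0*S^{l-2}$.

Joining the embeddings of (E3) with $S^{l-2}$ realizes every positive odd value of $|\mathrm{lk}_\Sigma(a)|$ in $S^d$.

Conversely, this number is odd in every embedding of $L$. Near a generic point of $S^{l-2}$, the embedding is the product of $\mathbb R^{l-2}$ with the cone on an embedding $E^-_{l+1,l+1}\to S^{2l+2}$. The sphere $a$ is homotopic in $L\setminus\Sigma$ to its copy in this link, so (E2) applies.

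### Linear relations

Let $K_0$ be a $2l$-complex and $A$ a subcomplex. Let $z=\sum c_is_i$ be an integer combination of oriented PL $l$-spheres in $K_0\setminus A$.

A *membrane for $z$ avoiding $A$* is attached as follows. Take an $(l+1)$-sphere with $\sum|c_i|$ holes. Glue $|c_i|$ of its boundary spheres to $s_i$, with the sign of $c_i$. For each $2l$-simplex not in $A$, identify an interior point of the membrane with a new interior point of that simplex. The cycle $z$ then bounds in the complement of $A$.

**Lemma 5.** *An embedding $K_0\subset S^d$ extends over any finite collection of membranes, provided each $z$ is null-homologous in the corresponding $S^d\setminus A$.*

*Proof.* Map collars of the membrane boundaries in general position. Since $(l+1)+2l=d$, there are only finitely many new double points. Shorter collars are therefore embedded.

The complement $M=S^d\setminus K_0$ is $(l-1)$-connected by general position, so
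$$\pi_l(M)=H_l(M)\cong H^{2l}(K_0).$$
For each membrane, the free ends of its collars represent a class in the kernel of $H^{2l}(K_0)\to H^{2l}(A)$. This kernel is generated by the meridians of the $2l$-simplices not in $A$.

Near each identification point, embed the membrane as the cone on an $l$-sphere that links the simplex a prescribed number of times. Choose these numbers to cancel the class. The rest of the membrane is a punctured sphere whose boundary classes sum to zero in $\pi_l(M)$, so it maps into $M$. Since $2(l+1)<d$, general position finishes the proof. ∎

### The reduction

Fix a system over $\mathbb Z_{(2)}$ from Lemma 1. Let $K_0$ be the disjoint union of the following pieces.

- Two copies $L_1,L_2$ of $L$, with spheres $a_i,\Sigma_i$.
- For each $j$, a product $F_j=S^l\times S^l$, with factors $v_j,b_j$.
- For each $j$, a product $G_j=S^l\times S^l$, with factors $u_j,c_j$. A copy of $Q_{l+1,2l}$ is glued to $G_j$ along $D'$, away from these factors. Write $b_j'=\partial D$.

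Form $K$ by attaching the following membranes.

| Cycle | Subcomplex avoided |
|---|---|
| $c_j$ | $\Sigma_1\cup\Sigma_2$ |
| $b_j-b_j'$ | $\Sigma_1\cup\Sigma_2\cup G_j$ |
| $\sum(\alpha_ju_j+\beta_jv_j)-a_i$, for each equation of type $i$ | $\Sigma_i$ |

Suppose $K$ embeds. Put $w_i=\mathrm{lk}_{\Sigma_i}$ and $t_i=w_i(a_i)$, which is odd. Evaluating $(w_1/t_1,w_2/t_2)$ on the $u_j,v_j$ gives vectors over $\mathbb Z_{(2)}$ that satisfy (1).

If a combination $w$ vanishes on $u_j$, then $w|_{G_j}=0$, because $w(c_j)=0$. Moreover $w(b_j)=0$, and $\mathrm{lk}_{G_j}(b_j)=\mathrm{lk}_{G_j}(b'_j)$ is odd. Equation (2) gives $w(v_j)=0$. So the vectors form a weak solution.

Conversely, take a strong solution $\mathbf v_j=x_j\mathbf u_j$ with odd common denominator $t$. Embed $L_1,L_2$ in disjoint balls with $w_i(a_i)=t$.

The restriction $H^{2l}(L_i)\to H^{2l}(\Sigma_i)$ is onto. By duality, the Hurewicz theorem and general position, the complement of $L_1\cup L_2$ contains disjoint $l$-spheres with linking vectors $t\mathbf u_j$. They are unknotted in $S^d$, so they have neighbourhoods $S^l\times D^{2l+1}$. Embed $G_j$ standardly in the $j$-th one, with $u_j$ parallel to the core. It has a product neighbourhood $G_j\times D^{l+1}$.

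Represent $x_j[u_j]$ by an embedded sphere $v'\subset G_j$: tube together parallel copies of $u_j$, or use a small sphere if $x_j=0$. Embed $F_j$ as $v'\times\partial D^{l+1}$. Put $Q_{l+1,2l}$ in a small ball missing $F_j$, and parametrize $b_j$ so that it links $G_j$ as $b'_j$ does.

Each cycle in the table now has linking number zero with each manifold it must avoid. Lemma 5 embeds $K$. Lemma 1 and the remark following it complete the reduction. ∎

## 8. Proof of Theorem C

Near a PL circle with three pages, the Alexander module satisfies a relation that is linear in the variable of the circle. Proposition 4 lets us build a complex that is incompatible with every such relation.

### A link

Take the closure of the 3-braid $\sigma_1\sigma_2^4\sigma_1^2\sigma_2^{-2}$ together with its axis $J_1$. The first two strands form a component $J_2$. The third forms an unknot $J_0$, which has linking number $\pm1$ with each of $J_1,J_2$. Let $X$ be the link exterior, and let $x,y,s$ be the meridians of $J_1,J_2,J_0$.

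By Morton's formula [Mo, Theorem 1], the Alexander polynomial is $\det(I-xB)$, where $B$ is the coloured reduced Burau matrix:
$$B=B_1B_2^2B_1^2B_2^{-1},\qquad B_1=\begin{pmatrix}-y&1\\0&1\end{pmatrix},\quad B_2=\begin{pmatrix}1&0\\y(1-s)&ys\end{pmatrix}.$$
Multiplying out gives
$$\Delta=1-\tau x-y^4s\,x^2,\qquad \tau=(1-y)(s^{-1}+y^3s^2)-(1-y)^3(1+ys).$$
This polynomial is irreducible in $\Lambda=\mathbb Q[x^{\pm1},y^{\pm1},s^{\pm1}]$. Indeed, its extreme coefficients in $x$ are units, so a factorization would express $\tau$ as a sum of two monomials. Its *$s$-span*, the largest exponent of $s$ minus the smallest, is $3$.

Double the solid torus exterior of $J_0$ to get $S^1\times S^2$, and let $J_3$ be the core of the second copy. Then $X$ is the exterior of $J=J_1\cup J_2\cup J_3$ in $S^1\times S^2$. Orient the components of $J$ to have degree one. After an isotopy, $J\subset S^1\times\operatorname{int}D^2_+$ for a disc $D^2_+\subset S^2$.

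### The complex

Write
$$S^4=(S^1\times D^3)\ \cup\ (S^1\times S^2\times[0,1])\ \cup\ (D^2\times S^2).$$
Let $S$ be the union of the following pieces:

- the book on $J\times\{0\}$ along its three components, with binding $C$;
- the cylinder $J\times[0,1]$;
- the cone on $J\times\{1\}$ from the centre of the ball $D^2\times D^2_+$;
- the sphere $\Sigma=0\times S^2$.

Thus $S$ consists of three discs with common boundary $C$ and common centre, together with a sphere attached at that centre.

To obtain $K$, first add the 2-skeleton of a triangulation of $S^1\times S^2\times\{\frac12\}$ in which $J$, $X$ and meridian discs of $J_1,J_2$ are subcomplexes. Next, for a point $z\notin D^2_+$, add the disc
$$(S^1\times z\times[\tfrac12,1])\cup(D^2\times z),$$
taking its boundary to lie in the 1-skeleton of $X$. This disc and the two meridian discs each cross $S$ once. Add a small copy of $Q_{2,2}$ at each of these three crossings.

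Everything except the book is a subpolyhedron outside $\operatorname{int}(S^1\times D^3)$. By Proposition 4, $K$ embeds topologically in $S^4$.

### There is no PL embedding

Suppose $K\subset S^4$ is PL, and put $M=S^4\setminus S$. It has the homotopy type of a finite complex. By duality, its nonzero Betti numbers are $1,3,2$, in degrees $0,1,2$.

The 2-skeleton of $X$ lies in $M$. By Proposition 3, $x$ and $y$ map, up to sign, to the meridians of two of the three discs, and $\mathrm{lk}_\Sigma(s)=\pm1$. Hence $H_1(X)\to H_1(M)$ is an isomorphism, and $x,y$ generate the kernel of $\mathrm{lk}_\Sigma$. Also $\mathrm{lk}_\Sigma(C)=\pm1$, since $C$ is homologous to $\pm s$ in $K\setminus\Sigma$.

Let $\mathcal O$ be the localization of $\Lambda$ at $(x-1,y-1,s-1)$. Write $\mathcal A(Y)=H_1(Y;\mathcal O)$ for homology with these local coefficients.

Over a local ring, a finite free chain complex is equivalent to a minimal one, whose ranks are its Betti numbers over the residue field. We draw two consequences.

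**(a)** If $Y\subset M$ is connected and homotopy finite, and $H_1(Y)\to H_1(M)$ is onto, then $\mathcal A(Y)\to\mathcal A(M)$ is onto. Indeed, the minimal complex of $(M,Y)$ vanishes in degree one.

**(b)** Both $\mathcal A(M)$ and $\mathcal A(X)$ are nonzero and have square presentation matrices. Their minimal complexes have the form $\mathcal O^2\to\mathcal O^3\to\mathcal O$. The entries of the last map generate the maximal ideal. By the Koszul complex, its kernel has three generators and one relation, and needs all three generators. Adding two more relations leaves a nonzero module with a $3\times3$ presentation.

The determinant for $\mathcal A(X)$ is its order $\Delta$, up to a unit. Since $\mathcal A(X)$ depends only on the 2-skeleton, (a) shows that $\Delta$ annihilates $\mathcal A(M)$.

Now let $Z$ be a regular neighbourhood of $C$ with $S$ removed. Cut the neighbourhood along a 3-disc transverse to an edge of $C$. This cuts $Z$ along a space $\Pi$, homotopy equivalent to a three-punctured sphere. The result $Z_0$ is a 4-ball minus a properly embedded copy of $(\text{tripod})\times I$. By duality, both inclusions $\Pi\to Z_0$ are homology equivalences.

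The coefficients on $\Pi$ and $Z_0$ involve only $x$ and $y$. Let $\mathcal O_0$ be the localization of $\mathbb Q[x^{\pm1},y^{\pm1}]$ at $(x-1,y-1)$. Minimal complexes show that the two inclusions induce isomorphisms
$$i_0,i_1\colon H_1(\Pi;\mathcal O_0)\longrightarrow H_1(Z_0;\mathcal O_0).$$
These modules are free of rank one.

In the Mayer–Vietoris sequence for regluing $Z$, the map on $H_1(-;\mathcal O)$ is $i_0-s'i_1$. Here $s'$ is $s^{\pm1}$ times a monomial in $x,y$, because $\mathrm{lk}_\Sigma(C)=\pm1$. The map on $H_0$ is multiplication by $1-s'$ on $\mathcal O/(x-1,y-1)$, which is injective. Therefore
$$\mathcal A(Z)\cong\mathcal O/(s'-\phi)\qquad\text{for some unit }\phi\in\mathcal O_0 .$$
The map $H_1(Z)\to H_1(M)$ is onto. Clearing denominators and applying (a), we find a nonzero $g\in\Lambda$ of $s$-span $1$ that annihilates $\mathcal A(M)$.

By (b), the support of $\mathcal A(M)$ contains a prime of height at most one. This prime contains $\Delta$ and $g$. Since $\Delta$ is irreducible, the prime is $(\Delta)$, and so $\Delta$ divides $g$ in $\Lambda$. This is impossible, because their $s$-spans are $3$ and $1$. ∎
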